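\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Blow up on prescribed compact sets]{Supercritical NLS solutions blow up on prescribed curves, surfaces and Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

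\begin{abstract}
For the focusing nonlinear Schr\"odinger equation on $\R^d$, we show that every nonempty compact subset of a smooth submanifold of codimension $k$ is the exact blow up set of a smooth finite energy solution, provided the equation has a self-similar profile in dimension $k$. This covers the cubic equation with $k=3$, and all powers $p$ slightly above $1+4/k$. We also show that blow up at the self-similar rate can only occur on sets of dimension at most $d-4/(p-1)$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the focusing nonlinear Schr\"odinger equation on $\R^d$, with $p>1$:
\begin{equation}\label{nls}
(NLS)
\begin{cases}
iu_t+\Delta u+|u|^{p-1}u=0,\\
u(t_0)=u_0\in H^\infty(\R^d):=\bigcap_{s}H^s(\R^d).
\end{cases}
\end{equation}
The following quantities do not depend on time:
\begin{itemize}
\item Mass: $\int |u|^2$,
\item Energy: $\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$,
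\item Momentum: $\Im\int\bar u\nabla u$.
\end{itemize}
Put $\alpha=\frac{2}{p-1}$. The set of solutions is invariant under:
\begin{enumerate}
\item translations in time and rigid motions of $\R^d$;
\item phase rotations $u\mapsto e^{i\theta}u$;
\item the scaling $u\mapsto\lambda^{\alpha}u(\lambda^2t,\lambda x)$.
\end{enumerate}

\subsection{The problem and the main results}
When $p\ge1+\frac4d$, solutions may blow up in finite time \cite{Gl}. We always place the blow up time at $t=0$, so that $u$ is defined on some interval $[-\delta,0)$. The \emph{blow up set} $\cB(u)$ consists of the points $x$ such that $u$ is unbounded in every neighborhood of $(0,x)$. Virial arguments, including recent ones that need no symmetry \cite{Ya}, do not locate this set. We ask which sets can occur.

Finite sets occur. For $p=1+\frac4d$, Merle \cite{Me} prescribed finitely many blow up points using pseudo-conformal bubbles, and Fan \cite{Fan} did so using log-log bubbles. For larger $p$, point singularities are constructed in \cite{MRS1,MRS2,BMR,DS}, and multi-bubble solutions of the energy supercritical equation in \cite{Li}.

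Round spheres also occur. Rapha\"el \cite{Ra} found radial solutions of the planar quintic equation that blow up on a circle. This was extended to spheres in higher dimensions in \cite{RS,HR2}, and Fan \cite{Fan} observed that finitely many concentric spheres can be combined. Axially symmetric solutions of the cubic equation in $\R^3$ can blow up on a circle \cite{HR1,Zw}. In each of these examples a rotational symmetry removes the variables tangent to the singular set. To our knowledge, every infinite blow up set found so far for \eqref{nls} has been a finite union of round spheres.

More is known for other equations. Smooth solutions of semilinear wave equations can blow up on arbitrary compact sets, see \cite{KL,KV,CMZ}. The same is true for Schr\"odinger equations with a non-conservative source term \cite{CHM}. These constructions perturb a solution of the ODE obtained by dropping the Laplacian. For \eqref{nls} that ODE preserves $|u|$, so it does not blow up.

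We prove that the blow up set of \eqref{nls} need not have any symmetry or any regularity.

\begin{thm}\label{main}
For each $k\ge1$ there is $p_k>1+\frac4k$ with the following property. Let $d\ge k$, and assume that
\begin{equation}\label{cases}
1+\tfrac4k<p<p_k,\qquad\text{or}\qquad k=3,\ p=3.
\end{equation}
Let $\Sigma\subset\R^d$ be a smooth embedded submanifold of codimension $k$, not necessarily closed, and let $K\subset\Sigma$ be any nonempty compact set. Then there are $\delta>0$ and a solution $u\in C([-\delta,0);H^\infty)$ of \eqref{nls}, with $xu\in L^2$, such that
\[
\cB(u)=K .
\]
More precisely:
\begin{itemize}
\item $u$ extends smoothly to $([-\delta,0]\times\R^d)\setminus(\{0\}\times K)$;
\item as $t\to0$, $|t|^{\alpha/2}|u(t,x)|$ tends to a positive constant uniformly for $x\in K$, and $\|\nabla u(t)\|_2\to\infty$;
\item for every multi-index $\beta$,
\begin{equation}\label{typeI}
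\|\partial_x^\beta u(t)\|_\infty\le C_\beta|t|^{-(\alpha+|\beta|)/2}.
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Here are some special cases.
\begin{enumerate}
\item In $\R^2$, for $p$ slightly above $5$, one can take any smooth simple closed curve, a segment, or the middle-thirds Cantor set.
\item In $\R^3$, for $p$ slightly above $3$, one can take any smooth knot or link. This equation and the previous one are energy subcritical.
\item For the cubic equation, every nonempty compact subset of $\R^n$ is a blow up set in $\R^{n+3}$. One can also take any finite set in $\R^3$, and any smooth simple closed curve for the energy critical equation in $\R^4$.
\end{enumerate}
In particular, every Hausdorff dimension in $[0,d-k]$ is attained.
\end{rem}

\begin{rem}
Assumption \eqref{cases} serves only to quote a self-similar profile in $\R^k$, from Bahri, Martel and Rapha\"el \cite{BMR} or from Donninger and Sch\"orkhuber \cite{DS}. Our proof applies to every pair $(k,p)$ with $0<\frac k2-\alpha<1$ for which there is a bubble in the sense of Definition \ref{bubble}. It does not cover the endpoint $p=1+\frac4k$, to which the log-log spheres above belong. We make no claim about stability.
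\end{rem}

The second theorem limits the size of the blow up set in the class \eqref{typeI}.

\begin{thm}\label{upper}
Let $p\ge1+\frac4d$, and let $u\in C([-\delta,0);H^\infty)$ be a solution of \eqref{nls} satisfying \eqref{typeI}. Then, for small $r>0$, the set $\cB(u)$ can be covered by $O(r^{-(d-2\alpha)})$ balls of radius $r$. Hence its upper Minkowski dimension is at most $d-\frac4{p-1}$.
\end{thm}

\begin{rem}
As $p\downarrow1+\frac4k$, this bound tends to the value $d-k$ reached in Theorem \ref{main}. For $p$ close to $1+\frac4k$, every compact submanifold of dimension $d-k$ is therefore a blow up set in the class \eqref{typeI}, and no submanifold of larger dimension is.
\end{rem}

\subsection{Notation}
We write $F(z)=|z|^{p-1}z$, $\jx=(1+|x|^2)^{1/2}$ and $s_k=\frac k2-\alpha$. The dot product of complex vectors is bilinear. The $L^q$ norm in space is $\|\cdot\|_q$. In an estimate $A\lesssim B$, the constant may depend on all fixed data, on the number of derivatives taken, and on arbitrary exponents called $N$ or $\epsilon$.

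We shall look for solutions without zeros. The function $u=e^\phi$ solves \eqref{nls} if and only if
\begin{equation}\label{N}
\cN(\phi):=i\phi_t+\Delta\phi+\nabla\phi\cdot\nabla\phi+e^{(p-1)\Re\phi}=0 .
\end{equation}
This equation has a smooth nonlinearity for every $p$. Note that
\begin{equation}\label{diff}
\begin{aligned}
\cN(\phi+h)-\cN(\phi)={}&ih_t+\Delta h+\nabla(2\phi+h)\cdot\nabla h\\
&+(p-1)(\Re h)\int_0^1e^{(p-1)\Re(\phi+\lambda h)}\,d\lambda .
\end{aligned}
\end{equation}

\subsection{A short review of Fan's construction, and heuristics for a continuum of bubbles}
The idea we take from \cite{Fan} is that blow up is local, even though \eqref{nls} has infinite speed of propagation. A bubble stays smooth away from its own singular point, so different bubbles affect each other only through harmless terms. Each bubble then has its own blow up time and position, and prescribing the blow up set amounts to tuning these parameters. In \cite{Fan} there are finitely many bubbles, and the tuning is done by a degree argument.

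We use a continuum of bubbles, one $k$-dimensional bubble in each normal space of $\Sigma$. The bubble over $\sigma\in\Sigma$ is set to blow up at a time $T(\sigma)\ge0$, and $T$ vanishes exactly on $K$. Neighboring bubbles are no longer far apart. However, if $T$ is flat enough, the configuration varies much more slowly along $\Sigma$ than across it, so the coupling is again of lower order.

There are now infinitely many parameters to tune. We therefore replace the degree argument by an expansion, and integrate backward from the blow up time as in \cite{Me}. This is our reason for choosing self-similar bubbles. They satisfy $|u|^{p-1}\lesssim|t|^{-1}$, so any instability, including those along $\Sigma$, costs at most a fixed power of $|t|$. An approximate solution whose error vanishes to infinite order absorbs this loss.

\subsection{Strategy and organization}
The main step is to show that the linearization around one bubble is onto at \emph{every} degree of homogeneity, once logarithms are allowed. No information on the location of its spectrum is needed. This removes the error to infinite order at $\{0\}\times K$. The smoothness of the bubble away from its singular point then lets us remove the error on the rest of $\{t=0\}$.

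Several tools come from elsewhere. Encoding $K$ as the zero set of a flat blow up time is the device of \cite{KV,CMZ,CHM}. Producing logarithmic terms from the poles of a meromorphic family is classical, see \cite{Mel}. Cazenave and Naumkin \cite{CN} introduced solutions bounded below by a power of $\jx$ in order to treat non-smooth nonlinearities. Theorem \ref{upper} rests on an analogue of the nondegeneracy theorem of Giga and Kohn \cite{GK} for the heat equation. We prove it by playing local bounds against global bounds on high derivatives, as in the propagation of regularity of \cite{RS,Fan}.

Sections \ref{one} and \ref{many} describe the one bubble model and the continuum model, and state Lemmas \ref{onto} and \ref{approx}. These are proved in Sections \ref{pone} and \ref{pmany}. Theorem \ref{main} is proved in Section \ref{pmain}, and Theorem \ref{upper} in Section \ref{pupper}. The Appendix derives the properties of the profiles that we use.

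\section{Description of the bubble and its linearization: one bubble model}\label{one}

\subsection{Description of the bubble}
Let $\tau$ denote the time left before a bubble blows up. Set
\[
\HH=\big([0,\infty)\times\R^k\big)\setminus\{(0,0)\},\qquad\rho(\tau,y)=(\tau+|y|^2)^{1/2}.
\]
A function $f$ on $\HH$ has \emph{degree} $z\in\C$ if $f(\lambda^2\tau,\lambda y)=\lambda^zf(\tau,y)$ for all $\lambda>0$.

\begin{defn}\label{bubble}
A bubble is a nowhere vanishing function $U\in C^\infty(\HH)$ which is radial in $y$, has a degree $\mu$ with $\Re\mu=-\alpha$, and solves
\[
-iU_\tau+\Delta_yU+F(U)=0 .
\]
\end{defn}

Smoothness up to $\tau=0$, for $y\ne0$, is part of the definition. If we write $U=\tau^{\mu/2}P(|y|/\sqrt\tau)$, the equation becomes
\begin{equation}\label{ode}
P''+\frac{k-1}rP'+\frac i2(rP'-\mu P)+F(P)=0 .
\end{equation}
We use two existence results, stated here after a rescaling of the profile.
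\begin{itemize}
\item \cite[Theorem 1]{BMR}. For each $k\ge1$ there is $p_k>1+\frac4k$ such that, if $1+\frac4k<p<p_k$, then for some $\mu$ with $\Re\mu=-\alpha$ equation \eqref{ode} has a nonzero radial solution $P\in C^2(\R^k)$ with
\begin{equation}\label{tail}
|P(r)|+r|P'(r)|\lesssim r^{-\alpha}\qquad(r\ge1).
\end{equation}
We decrease $p_k$, if necessary, so that $s_k<1$ in this range.
\item \cite[Theorem 1.1]{DS}, whose proof is computer assisted. If $k=p=3$, then for some $\mu$ with $\Re\mu=-1$ equation \eqref{ode} has a nonzero radial solution $P\in C^\infty\cap L^4\cap\dot H^1(\R^3)$. Here $s_k=\frac12$.
\end{itemize}

\begin{lem}\label{exist}
In both cases, $\tau^{\mu/2}P(|y|/\sqrt\tau)$ extends to a bubble.
\end{lem}

The proof is in the Appendix. From now on a bubble $U$ is fixed.

\subsection{Description of the linearized problem}
For $n\in\mathbb Z$, let $\cP_n$ be the space of finite sums of functions
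\begin{equation}\label{Pn}
\rho^n(\log\rho)^j\,Y(y/\rho)\,h(|y|^2/\rho^2),
\end{equation}
where $j\ge0$ is an integer, $Y$ is a real polynomial and $h\in C^\infty([0,1];\C)$. These spaces are stable under conjugation, and
\[
\cP_n\cP_{n'}\subset\cP_{n+n'},\qquad\partial_y\cP_n\subset\cP_{n-1},\qquad\partial_\tau\cP_n\subset\cP_{n-2}.
\]
The function $\rho^{-\mu}U$ is a smooth, radial, nowhere vanishing function of $y/\rho$ in the closed unit ball. Therefore
\begin{equation}\label{Phi}
U=e^\Phi,\qquad\Phi=\mu\log\rho+h_0(|y|^2/\rho^2)\in\cP_0,\qquad|U|^{p-1}\in\cP_{-2}.
\end{equation}
Linearizing the $k$-dimensional version of \eqref{N} at $\Phi$ gives the real-linear operator
\begin{equation}\label{L}
\cL w=-iw_\tau+\Delta_yw+2\nabla_y\Phi\cdot\nabla_yw+(p-1)|U|^{p-1}\Re w .
\end{equation}

\begin{lem}\label{onto}
For every $n\in\mathbb Z$, the map $\cL:\cP_n\to\cP_{n-2}$ is onto.
\end{lem}

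\section{Description of the approximate solution: continuum model}\label{many}

\subsection{Description of the geometry and of the blow up times}
Replace $\Sigma$ by a relatively compact open neighborhood of $K$ in $\Sigma$. It then has a tubular neighborhood $\cU$, in which each point is uniquely written as $x=\sigma+y$, with $\sigma\in\Sigma$ and $y$ a small normal vector at $\sigma$. A local orthonormal normal frame identifies $y$ with a vector of $\R^k$. We do not assume that there is a global frame.

Choose $g_K\in C^\infty(\Sigma)$, $g_K\ge0$, with zero set exactly $K$. Define $T=e^{-1/g_K}$ outside $K$, and $T=0$ on $K$. Then $T$ is smooth, and locally on $\Sigma$
\begin{equation}\label{T}
|\partial_\sigma^\gamma T|\lesssim T^{1-\epsilon}\qquad\text{for all $\gamma$ and all }\epsilon\in(0,1).
\end{equation}
For $-1\le t\le0$ we substitute
\[
\tau=T(\sigma)-t .
\]
This turns $\rho$, $U$ and $\Phi$ into functions of $(t,x)$, independent of the frame. We have
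\begin{equation}\label{rho}
\rho^2=|t|+T(\sigma)+|y|^2,
\end{equation}
so $\rho$ vanishes exactly on $\{0\}\times K$.

\subsection{Description of the approximate solution}
Fix an integer $\ell>\frac d2+1$ with $\ell\ge\alpha$.

\begin{lem}\label{approx}
There are a bounded neighborhood $\cU_0\subset\cU$ of $K$ and a smooth function $\phi$ on $([-1,0]\times\R^d)\setminus(\{0\}\times K)$ such that
\begin{gather}
\phi=\Phi+O(\rho^{1/2})\ \text{ for }x\in\cU_0,\qquad\phi=-\ell\log\jx+O(1)\ \text{ for }x\notin\cU_0,\label{a1}\\
|\partial_x^\beta\phi|\lesssim|t|^{-|\beta|/2}\qquad\text{for all }\beta\ne0,\label{a2}\\
|\partial_x^\beta\cN(\phi)|\lesssim|t|^N\jx^{-N}\qquad\text{for all $\beta$ and $N$}.\label{a3}
\end{gather}
\end{lem}

\section{Proof of Lemma \ref{onto}: One Bubble Model}\label{pone}

\subsection{Setting up}
We first make the problem complex-linear. Put $\Phi_+=\Phi$ and $\Phi_-=\bar\Phi$. For $W=(w_+,w_-)$, define
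\[
(\mathbb LW)_\pm=\mp i\partial_\tau w_\pm+\Delta_yw_\pm+2\nabla_y\Phi_\pm\cdot\nabla_yw_\pm+\tfrac{p-1}2|U|^{p-1}(w_++w_-).
\]
If $\mathbb LW=(f,\bar f)$, then $w=\frac12(w_++\overline{w_-})$ solves $\cL w=f$.

Every polynomial is a sum of homogeneous harmonic polynomials multiplied by powers of $|y|^2$. So it is enough to find $W\in\cP_n\times\cP_n$ with
\begin{equation}\label{goal}
\mathbb LW=Y(y)\,\rho^{n-2-m}(\log\rho)^j\,h(|y|^2/\rho^2),
\end{equation}
where $Y\neq0$ is a homogeneous harmonic polynomial of degree $m$ and $h\in C^\infty([0,1];\C^2)$. We shall construct a meromorphic map $z\mapsto H_z$, from $\C$ to $C^\infty([0,1];\C^2)$, such that
\begin{equation}\label{family}
W_z=Y(y)\rho^{z-m}H_z(|y|^2/\rho^2)\quad\text{solves}\quad\mathbb LW_z=Y(y)\rho^{z-2-m}h(|y|^2/\rho^2).
\end{equation}
This suffices. Indeed, expand \eqref{family} in a Laurent series at $z=n$. The pole has finite order, so the coefficient of $(z-n)^j$ in $j!\,W_z$ belongs to $\cP_n\times\cP_n$, and it solves \eqref{goal}.

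Equation \eqref{family} is a second order ODE for a $\C^2$-valued function. Its only singular points correspond to $y=0$ and to $\tau=0$. We solve it near each of them and then match the solutions.

\subsection{Solutions that are smooth at $y=0$}
Write $W_z=Y(y)\tau^{(z-m)/2}g(r)$ with $r=|y|/\sqrt\tau$. The equation takes the form
\[
g''+\frac{k+2m-1}rg'=e-rA_0g'-B_0g ,
\]
where the vector $e$ and the matrices $A_0,B_0$ are smooth and even in $r$, and entire in $z$. With the condition $g'(0)=0$, it is equivalent to the Volterra equation
\[
g'(r)=r\int_0^1\lambda^{k+2m-1}(e-rA_0g'-B_0g)\big|_{\lambda r}\,d\lambda .
\]
By Picard iteration, for each $c\in\C^2$ there is a unique $C^1$ solution with $g(0)=c$. It is even in $r$, affine in $c$ and entire in $z$. The integral operator gains one derivative, since
\[
\frac d{dr}\Big(r\int_0^1\lambda^{a}f(\lambda r)\,d\lambda\Big)=f(r)-a\int_0^1\lambda^af(\lambda r)\,d\lambda .
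\]
So $g$ is smooth, and it is entire in $z$ with values in $C^\infty([-1,1])$. Being even, it is a smooth function of $r^2$.

\subsection{Solutions that are smooth at $\tau=0$}
Now write $W_z=Y(y)|y|^{z-m}G(\theta)$ with $\theta=\tau/|y|^2\in[0,1]$. By \eqref{Phi}, both $y\cdot\nabla_y\Phi$ and $|y|^2|U|^{p-1}$ are smooth functions of $\theta$. With $J=\operatorname{diag}(1,-1)$, the equation becomes
\begin{equation}\label{far}
4\theta^2G''-iJG'+\theta A_1G'+B_1G=E,
\end{equation}
where $A_1,B_1,E$ are smooth on $[0,1]$ and entire in $z$.

We claim that for each $c'\in\C^2$ there is a solution $G\in C^\infty([0,1])$ with $G(0)=c'$, which is affine in $c'$ and entire in $z$.

First, \eqref{far} has a unique formal solution $\sum G_l\theta^l$ with $G_0=c'$. Indeed, the coefficient of $\theta^l$ in the equation expresses $(l+1)JG_{l+1}$ in terms of $G_0,\dots,G_l$. Each $G_l$ is entire in $z$.

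Next we bound the growth of true solutions. Introduce
\[
X=(X_1,X_2)=(4\theta^2G',\ 4\theta^2G'-iJG).
\]
Then $|G|+\theta^2|G'|\sim|X|$, and \eqref{far} is equivalent to
\begin{equation}\label{X}
X'=\frac1{4\theta^2}(iJX_1,0)+\frac1\theta B_2X+(E,E),
\end{equation}
with $B_2$ smooth on $[0,1]$ and entire in $z$. The first term is skew-Hermitian. Hence, for $z$ in a fixed disc, there is $C_1$ such that the propagator of \eqref{X} satisfies
\[
\|S(\theta,\theta')\|\le(\theta/\theta')^{C_1}\qquad(0<\theta'\le\theta\le1).
\]

Take $N>C_1$. The polynomial $\sum_{l\le N}G_l\theta^l$ solves \eqref{far} with $E$ replaced by $E-E_N$, where $E_N$ is smooth and $E_N=O(\theta^N)$. Add to it the function that corresponds to
\[
X(\theta)=\int_0^\theta S(\theta,\theta')(E_N,E_N)(\theta')\,d\theta'=O(\theta^{N+1}).
\]
The result is an exact solution of \eqref{far} on $(0,1]$. It does not depend on $N$, because the propagator bound shows that a homogeneous solution of \eqref{X} of size $O(\theta^{C_1+1})$ is zero. Differentiating \eqref{X} repeatedly gives $\partial_\theta^lX=O(\theta^{N+1-2l})$. Since $N$ is arbitrary, $G$ is smooth up to $\theta=0$. All these bounds are locally uniform in $z$, and the claim follows.

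\subsection{Matching}
The two solutions agree if and only if their values and first derivatives agree at $r=\theta=1$. This is a linear system
\[
D(z)\begin{pmatrix}c\\c'\end{pmatrix}=b(z),
\]
where the $4\times4$ matrix $D$ and the vector $b$ are entire, and $b=0$ when $h=0$. If $\det D\not\equiv0$, Cramer's rule gives the meromorphic family \eqref{family}.

Suppose that $\det D(z)=0$ for some real $z<\alpha-\frac k2$. Then there is a nonzero $W\in C^\infty(\HH;\C^2)$ of degree $z$ with $\mathbb LW=0$. Let $V=(v_+,v_-)=(Uw_+,\bar Uw_-)$. Using the equation for $U$, we get
\[
|\mp i\partial_\tau v_\pm+\Delta_yv_\pm|\le p|U|^{p-1}|V|\lesssim\tau^{-1}|V|,
\]
with a constant independent of $z$. By homogeneity, $V(\tau)\in H^2(\R^k)$ for $\tau>0$, and
\[
\|V(\tau)\|_2=\tau^{\frac{z-\alpha}2+\frac k4}\|V(1)\|_2\ne0 .
\]
On the other hand, the $L^2$ estimate for the Schr\"odinger equation gives
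\[
\Big|\frac d{d\tau}\log\|V(\tau)\|_2\Big|\le\frac{C_0}\tau,
\]
with $C_0$ independent of $z$. Thus $|\frac{z-\alpha}2+\frac k4|\le C_0$. It follows that $\det D(z)\ne0$ for all sufficiently negative $z$. Lemma \ref{onto} is proved.

\section{Proof of Lemma \ref{approx}: Continuum Model}\label{pmany}

\subsection{Classes of functions}
In this subsection and the next, functions are defined on $([-1,0]\times\cU)\setminus(\{0\}\times K)$. Derivatives are taken in local coordinates $(t,\sigma,y)$. Estimates are uniform in $t$ and locally uniform in $x\in\cU$.

\begin{itemize}
\item $\cO_n$ is the space of smooth functions $f$ with
\[
|\partial_t^l\partial_y^\beta\partial_\sigma^\gamma f|\lesssim\rho^{n-2l-|\beta|-\epsilon}\qquad\text{for all $l,\beta,\gamma$ and all }\epsilon>0.
\]
\item $\cC_0$ is the space of smooth real functions of $\sigma$. For $j\ge1$, $\cC_j$ consists of those which, together with all their derivatives, are $O(T^{j-\epsilon})$ for every $\epsilon\in(0,1)$.
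\item $\cA_n$ is the space of functions that are, locally over $\Sigma$, finite sums of terms
\[
c(\sigma)\,H(T(\sigma)-t,y),\qquad c\in\cC_j,\quad H\in\cP_{n-2j},\quad j\ge0.
\]
\item $\cE_n$ is the space of functions $f$ for which there are $f_l\in\cA_l$, $l\ge n$, with $f-\sum_{n\le l<N}f_l\in\cO_N$ for every $N\ge n$.
\end{itemize}
A change of normal frame replaces the polynomial $Y$ in \eqref{Pn} by a polynomial with coefficients in $\cC_0$. So these classes do not depend on the frame. By a partition of unity, membership in them can be checked locally over $\Sigma$.

By \eqref{T}, all derivatives of $T$ lie in $\cC_1$. Also $\cC_j\cC_{j'}\subset\cC_{j+j'}$. Hence the identity
\[
\partial_\sigma\big(c\,H(T-t,y)\big)=(\partial_\sigma c)H+c\,(\partial_\sigma T)\,\partial_\tau H
\]
shows that $\partial_\sigma$ preserves $\cA_n$. This is the precise sense in which neighboring bubbles decouple. The derivatives $\partial_y$ and $\partial_t$ lower the index by $1$ and $2$, and indices add under multiplication. Since $T\le\rho^2$ by \eqref{rho}, we have $\cA_n\subset\cO_n$. The same rules for derivatives and products hold for $\cO_n$ and $\cE_n$.

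Taylor expansion in $y$ shows that a smooth function of $x$ lies in $\cE_0$, and in $\cE_1$ if it vanishes on $\Sigma$. At $y=0$, the Euclidean metric in the coordinates $(\sigma,y)$ is block diagonal, and its $y$ block is the identity. Therefore, for $f\in\cE_n$ and $g\in\cE_{n'}$,
\begin{equation}\label{geom}
\Delta f-\Delta_yf\in\cE_{n-1},\qquad\nabla f\cdot\nabla g-\nabla_yf\cdot\nabla_yg\in\cE_{n+n'-1}.
\end{equation}
Elements of $\cE_1$ are locally bounded, so Taylor's formula for the exponential gives
\begin{equation}\label{exp}
\int_0^1e^{f+\lambda g}\,d\lambda\in1+\cE_1\qquad\text{for }f,g\in\cE_1 .
\end{equation}

Finally, let $\cL$ act on functions of $(t,x)$ by formula \eqref{L}, with $i\partial_t$ in place of $-i\partial_\tau$. This operator does not depend on the frame, and it commutes with multiplication by real functions of $\sigma$. Lemma \ref{onto} and a locally finite partition of unity on $\Sigma$ show that
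\begin{equation}\label{ontoA}
\cL:\cA_n\to\cA_{n-2}\quad\text{is onto for every }n.
\end{equation}
Since $n-2j$ can be negative, Lemma \ref{onto} is needed here for negative indices as well.

\subsection{Removing the error at $\{0\}\times K$}
We construct $\phi_n\in\cA_n$, $n\ge1$, such that $\phi^{(n)}=\Phi+\phi_1+\dots+\phi_n$ satisfies
\begin{equation}\label{ind}
\cN(\phi^{(n)})\in\cE_{n-1}.
\end{equation}
For $n=0$, this follows from the equation for $U$, from $\Phi\in\cA_0$ and from \eqref{geom}.

Assume \eqref{ind} for $n-1$, so that $\cN(\phi^{(n-1)})\in f+\cE_{n-1}$ for some $f\in\cA_{n-2}$. By \eqref{ontoA}, there is $\phi_n\in\cA_n$ with $\cL\phi_n=-f$. We have $\phi^{(n-1)}-\Phi\in\cE_1$ and $|U|^{p-1}\in\cA_{-2}$. So \eqref{diff}, \eqref{geom} and \eqref{exp} give
\[
\cN(\phi^{(n)})-\cN(\phi^{(n-1)})-\cL\phi_n\in\cE_{n-1}.
\]
This proves \eqref{ind}.

We sum the series by Borel's method. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The functions $\chi(\rho/\varepsilon)$, $0<\varepsilon<1$, are bounded in $\cO_0$. Hence $\chi(\rho/\varepsilon)\phi_n\to0$ in the Fr\'echet space $\cO_{n-1}$ as $\varepsilon\to0$. If $\varepsilon_n\to0$ fast enough, then
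\[
\phi^\flat=\Phi+\sum_{n\ge1}\chi(\rho/\varepsilon_n)\phi_n
\]
satisfies $\phi^\flat-\phi^{(n)}\in\cO_{n+1}$ for all $n\geq 0$. By \eqref{diff} and \eqref{ind},
\begin{equation}\label{flat}
\phi^\flat-\Phi\in\cO_1,\qquad\cN(\phi^\flat)\in\bigcap_N\cO_N .
\end{equation}

\subsection{Removing the error on the rest of $\{t=0\}$}
Take $\zeta\in C_c^\infty(\cU)$ equal to $1$ on a neighborhood $\cU_0$ of $K$, and set
\[
\phi^\sharp=\zeta\phi^\flat-(1-\zeta)\,\ell\log\jx .
\]
This function satisfies \eqref{a1}. It also satisfies \eqref{a2}. Indeed, $|\partial_y^\beta\Phi|\lesssim\rho^{-|\beta|}$ for $\beta\ne0$ by \eqref{Phi}. Derivatives that involve $\sigma$ are covered by $\Phi\in\cO_0$, the correction $\phi^\flat-\Phi$ is covered by \eqref{flat}, and $\rho\ge|t|^{1/2}$.

Let $\cF_n$ be the space of smooth functions $f$ on $[-1,0]\times\R^d$ such that, for all $l,\beta,N$,
\[
|\partial_t^l\partial_x^\beta f|\lesssim\jx^{-2n-2l-|\beta|}\ \text{ everywhere},\qquad|\partial_t^l\partial_x^\beta f|\lesssim\rho^N\ \text{ for }x\in\cU_0 .
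\]
By \eqref{flat} and $\ell(p-1)\ge2$, the function $\cN(\phi^\sharp)$, extended by zero to $\{0\}\times K$, lies in $\cF_1$. We need two more facts.
\begin{enumerate}
\item If $f\in\cF_n$, then $f(0,\cdot)\in\cF_n$, $t^nf(0,\cdot)\in\cF_0$ and $f-f(0,\cdot)\in t\cF_{n+1}$. This follows from Taylor's formula, because $\rho$ increases with $|t|$.
\item Let $\phi\in\phi^\sharp+\cF_0$. Near $K$, each derivative of $\nabla\phi$ and of $e^{(p-1)\Re\phi}$ is bounded by a negative power of $\rho$. For large $x$, their derivatives $\partial_t^l\partial_x^\beta$ are $O(\jx^{-1-2l-|\beta|})$ and $O(\jx^{-2-2l-|\beta|})$ respectively. Hence $\Delta$, $\nabla\phi\cdot\nabla$ and multiplication by $e^{(p-1)\Re\phi}$ all map $\cF_n$ to $\cF_{n+1}$.
\end{enumerate}

We now construct time independent functions $\psi_n\in\cF_n$ such that
\begin{equation}\label{ind2}
\cN\Big(\phi^\sharp+\sum_{l=1}^nt^l\psi_l\Big)\in t^n\cF_{n+1}.
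\end{equation}
We have seen this for $n=0$. Suppose that the error after step $n-1$ is $t^{n-1}f$ with $f\in\cF_n$, and put $\psi_n=\frac inf(0,\cdot)$. Apply \eqref{diff} with $h=t^n\psi_n$. By the first fact, $t^{n-1}f+ih_t\in t^n\cF_{n+1}$. By the second, the other terms lie in $t^n\cF_{n+1}$ too. This proves \eqref{ind2}.

The functions $\jx^{2n}\psi_n$ are bounded with all their derivatives. By Borel's lemma, there is a function $\Psi(\theta,x)$, bounded with all its derivatives, whose Taylor series at $\theta=0$ is $\sum_{n\ge1}\theta^n\jx^{2n}\psi_n$. Define
\[
\phi=\phi^\sharp+\Psi(t\jx^{-2},x).
\]
The last term and all its $x$ derivatives are $O(|t|)$, so \eqref{a1} and \eqref{a2} still hold. Let $h=\phi-\phi^\sharp-\sum_{l\le n}t^l\psi_l$. Every $x$ derivative of $h$ and of $h_t$ is $O(|t|^n\jx^{-2n})$. So \eqref{diff}, \eqref{a1}, \eqref{a2} and \eqref{ind2} give
\[
|\partial_x^\beta\cN(\phi)|\lesssim|t|^{n-1-|\beta|/2}\jx^{-2n}.
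\]
As $n$ is arbitrary, \eqref{a3} follows. Lemma \ref{approx} is proved.

\section{Proof of Main Theorem}\label{pmain}

\subsection{Preparation}
Let $u_a=e^\phi$, with $\phi$ from Lemma \ref{approx}, and let $R=u_a\cN(\phi)$. By \eqref{a1},
\begin{equation}\label{size}
\jx^{-\ell}\lesssim|u_a|\lesssim|t|^{-\alpha/2}\jx^{-\ell},\qquad|u_a|^{p-1}\lesssim|t|^{-1}.
\end{equation}
The function $u=u_a+w$ solves \eqref{nls} if
\begin{equation}\label{w}
iw_t+\Delta w+\cG(w)+R=0,\qquad\cG(w)=F(u_a)\big(F(1+q)-1\big),\quad q=w/u_a .
\end{equation}
The map $q\mapsto F(1+q)-1$ is smooth on $|q|<1$ and vanishes at $0$.

Put $D=|t|^{1/2}\partial_x$ and
\[
\|w\|_{s,t}^2=\sum_{|\beta|+|\gamma|\le s}\|x^\gamma D^\beta w\|_2^2 .
\]
For different $t<0$ these norms are equivalent. They define a space $X^s$ on which $e^{it\Delta}$ is a strongly continuous group. By \eqref{a2} and \eqref{a3},
\begin{equation}\label{R}
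\|R(t)\|_{s,t}\lesssim|t|^N\qquad\text{for all $s$ and $N$}.
\end{equation}

By \eqref{a2}, we have $|D^\beta f|\lesssim|f|$ for each of $f=u_a$, $1/u_a$ and $F(u_a)$. In particular,
\begin{equation}\label{q}
|D^\beta q|\lesssim|u_a|^{-1}\sum_{|\beta'|\le|\beta|}|D^{\beta'}w| .
\end{equation}
Let $s\ge s_0:=2(\ell+d+1)$. From \eqref{size}, \eqref{q} and the Sobolev inequality at scale $|t|^{1/2}$,
\begin{equation}\label{sob}
\sum_{|\beta|\le s/2}\|D^\beta q\|_\infty\lesssim|t|^{-d/4}\|w\|_{s-1,t}.
\end{equation}

Suppose that $|q|\le\frac12$ and that the left side of \eqref{sob} is at most $A$. When we expand $D^\beta\cG(w)$ with $|\beta|\le s$, at most one factor $q$ or $\bar q$ in each term carries more than $s/2$ derivatives. Estimate the factor with the most derivatives by \eqref{q}, and the others by $A$. With \eqref{size}, this gives
\begin{equation}\label{tame}
\|\cG(w)\|_{s,t}\le C(s,A)|t|^{-1}\|w\|_{s,t}.
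\end{equation}
The same expansion shows that $\cG$ is Lipschitz on bounded subsets of $\{w\in X^s:|q|\le\frac12\}$, locally uniformly in $t<0$. So \eqref{w} is locally well posed in $X^s$, and a solution can be continued as long as its $X^s$ norm is bounded and $|q|\le\frac14$.

Now apply $x^\gamma D^\beta$ to \eqref{w}. Differentiating $|t|^{|\beta|/2}$ costs a factor $O(|t|^{-1})$. The commutator $[\Delta,x^\gamma]$ trades a power of $x$ for a derivative, which costs $O(|t|^{-1/2})$. Under the hypotheses of \eqref{tame}, the $L^2$ estimate therefore yields
\begin{equation}\label{energy}
\Big|\frac d{dt}\|w\|_{s,t}\Big|\le C(s,A)|t|^{-1}\|w\|_{s,t}+\|R\|_{s,t}.
\end{equation}

\subsection{Integration backward from the blow up time}
Let $t_n\uparrow0$, and let $w_n$ solve \eqref{w} for $t\le t_n$, with $w_n(t_n)=0$. We use the bootstrap hypothesis
\begin{equation}\label{boot}
\|w_n(t)\|_{s_0,t}\le|t|^d .
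\end{equation}
If $|t|\le\delta$ and $\delta$ is small, then \eqref{boot} and \eqref{sob} give $|q|\le\frac14$ and allow $A=1$. On any interval $[t,t_n]\subset[-\delta,0)$ where \eqref{boot} holds, \eqref{energy} and \eqref{R} imply, for $s=s_0$,
\begin{equation}\label{gron}
\|w_n(t)\|_{s,t}\le\int_t^{t_n}\Big(\frac{|t|}{|t'|}\Big)^{C(s,A)}\|R(t')\|_{s,t'}\,dt'\le C_{s,N}|t|^N\qquad\text{for all }N.
\end{equation}
The constants do not depend on $n$ or $\delta$. Taking $N=d+1$ and decreasing $\delta$, we improve \eqref{boot} by a factor $\frac12$. So $w_n$ exists on $[-\delta,t_n]$, with $\delta$ independent of $n$.

Estimate \eqref{gron} holds on the same interval for every $s\ge s_0$. Indeed, if it holds for $s-1$, then \eqref{sob} provides a constant $A$ for the index $s$, and we can apply \eqref{energy} again.

The embedding $X^{s+1}\subset X^s$ is compact, and the equation bounds $\partial_tw_n$. So a subsequence of $w_n$ converges in every $X^s$, locally uniformly on $[-\delta,0)$. The limit $w$ solves \eqref{w} with $|q|\le\frac14$, and every Schwartz seminorm of $w(t)$ is $O(|t|^N)$ for all $N$.

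\subsection{Identification of the blow up set}
Let $u=u_a+w$. Since $|D^\beta u_a|\lesssim|u_a|$ and $\ell>\frac d2+1$, we get from \eqref{size} that $u\in C([-\delta,0);H^\infty)$, that $xu\in L^2$, and that \eqref{typeI} holds.

Near a point outside $K$, all space derivatives of $u$ are bounded up to $t=0$, and $|u|$ is bounded below. By the equation, all time derivatives are bounded there too. So $u$ extends smoothly to $t=0$ outside $K$.

Near $K$, \eqref{a1} and the bound on $w$ give
\begin{equation}\label{asym}
u(t,\sigma+y)=U\big(T(\sigma)-t,y\big)\big(1+O(\rho^{1/2})\big).
\end{equation}
On $K$ we have $T=0$ and $y=0$, so $|t|^{\alpha/2}|u|\to|U(1,0)|>0$ uniformly. Hence $\cB(u)=K$.

Finally, $T\le|t|$ on a ball in $\Sigma$ of radius $c/|\log|t||$ around a point of $K$. For $\sigma$ in this ball and $|y|\le|t|^{1/2}$, \eqref{asym} gives $|u|\gtrsim|t|^{-\alpha/2}$. Since $s_k<1$,
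\[
\int|u(t)|^{p+1}\gtrsim|t|^{s_k-1}\,|\log|t||^{-(d-k)}\to\infty .
\]
Conservation of energy now shows that $\|\nabla u(t)\|_2\to\infty$. Together with Lemma \ref{exist}, this proves Theorem \ref{main}.

\section{Proof of Theorem \ref{upper}: Propagation of Regularity}\label{pupper}
The bounds \eqref{typeI} are invariant under scaling. In this section, constants may depend on the $C_\beta$. We shall prove the following criterion.

\begin{lem}\label{epsreg}
There are $\varepsilon_0,R_0>0$ with the following property. If a solution $u\in C([-1,0);H^\infty)$ satisfies \eqref{typeI}, and $|u(-1)|\le\varepsilon_0$ on $B(x_0,R_0)$, then $x_0\notin\cB(u)$.
\end{lem}

The theorem follows from it. Let $x_0\in\cB(u)$ and $t=-r^2\geq-\delta$. By the lemma and scaling, $|u(t)|>\varepsilon_0r^{-\alpha}$ at some point of $B(x_0,R_0r)$. The bound on $\nabla u$ in \eqref{typeI} then gives
\[
\int_{B(x_0,(R_0+1)r)}|u(t)|^2\gtrsim r^{d-2\alpha}.
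\]
By conservation of mass, a disjoint family of such balls has $O(r^{-(d-2\alpha)})$ members. The doubles of the balls in a maximal family cover $\cB(u)$.

Below, $\Pi_\lambda$, for $\lambda=1,2,4,\dots$, are the inhomogeneous Littlewood--Paley projections. Integration by parts in the kernel gives the standard bound
\begin{equation}\label{mult}
\|e^{it\Delta}\Pi_\lambda f\|_\infty\lesssim(1+\lambda^2|t|)^{d}\|\Pi_\lambda f\|_\infty .
\end{equation}

\subsection{A local estimate}
\begin{lem}\label{local}
Let $\Lambda\ge2$, and let $iv_t+\Delta v=Vv+f$ on $[-1,t_1]\times\R^d$, where $t_1<0$ and $V$ is real and bounded. Assume that
\[
\|\partial_x^\beta v\|_\infty\lesssim\Lambda^{(\alpha+|\beta|)/2}\ \text{ for all }\beta,\qquad\|f\|_\infty\lesssim\Lambda^{p\alpha/2}.
\]
If $|v(-1,x)|\le a$ and $|f(t,x)|\le a$ whenever $|x-x_0|\le\Lambda^2$, then for every $N$,
\[
|v(t,x_0)|\lesssim\Lambda^da+\Lambda^{-N}\qquad(-1\le t\le t_1).
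\]
\end{lem}

\begin{proof}
Let $\chi=e^{-\langle(x-x_0)/\Lambda\rangle}$ and $m(t)=\|\chi v(t)\|_2$. For every $j$ we have $\|\chi v\|_{H^j}\lesssim\Lambda^{(d+\alpha+j)/2}$. Taking $j$ large, we see that the part of $\chi v$ at frequencies above $\Lambda$ has $H^d$ norm $O(\Lambda^{-N})$. Therefore
\[
\|\chi\nabla v\|_2\lesssim\Lambda m+\Lambda^{-N},\qquad\|\chi v\|_\infty\lesssim\Lambda^{d/2}m+\Lambda^{-N}.
\]
Since $V$ is real and $|\nabla\chi|\le\Lambda^{-1}\chi$, the local mass identity gives
\[
m'\lesssim\Lambda^{-1}\|\chi\nabla v\|_2+\|\chi f\|_2\lesssim m+\Lambda^{d/2}a+\Lambda^{-N}.
\]
Also $m(-1)\lesssim\Lambda^{d/2}a+\Lambda^{-N}$. We conclude by Gronwall's inequality.
\end{proof}

\subsection{Proof of Lemma \ref{epsreg}}
Fix
\[
\eta=\min\Big(\frac\alpha4,\frac1{12p}\Big),\qquad L=\max\Big(4\alpha,\frac{d(p+1)}{p-1}\Big).
\]

\emph{Step 1.} There is $\Lambda_0\geq2$ such that, for $\Lambda\ge\Lambda_0$,
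\begin{equation}\label{step}
|u(-1)|\le\Lambda^{-L}\text{ on }B(x,2\Lambda^2)\ \Longrightarrow\ |u(t,x)|\le\Lambda^{\eta-L}\text{ for }-1\le t\le-\Lambda^{-1}.
\end{equation}
To see this, we use Lemma \ref{local} three times on this time interval. Applied to $u$, with $V=-|u|^{p-1}$ and $f=0$, it gives $|u|\lesssim\Lambda^{d-L}$ on $B(x,\Lambda^2)$.

Next let $u_1=e^{i(t+1)\Delta}u(-1)$. By \eqref{mult}, all space derivatives of $u_1$ are $O(1)$. So Lemma \ref{local} applies to $u_1$ with $\Lambda^{\eta/(2d)}$ in place of $\Lambda$, and gives $|u_1(t,x)|\lesssim\Lambda^{\eta/2-L}$.

Finally, apply it to $u-u_1$, with $V=0$ and $f=-F(u)$. We get
\[
|(u-u_1)(t,x)|\lesssim\Lambda^{d+p(d-L)}\le\Lambda^{-L}.
\]
This proves \eqref{step}.

\emph{Step 2.} Define $t_0=-1$ and
\[
\Lambda_j=\Lambda_0|t_j|^{-(\alpha/2-\eta)/L},\qquad t_{j+1}=t_j/\Lambda_j,\qquad a_j=\Lambda_0^{-L}|t_j|^{-\eta}.
\]
Then $a_j=\Lambda_j^{-L}|t_j|^{-\alpha/2}$ and $a_{j+1}=\Lambda_j^\eta a_j$. After rescaling, \eqref{step} says that if $|u(t_j)|\le a_j$ on $B(x,2\Lambda_j^2|t_j|^{1/2})$, then $|u(t,x)|\le a_{j+1}$ for $t_j\le t\le t_{j+1}$.

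Since $\Lambda_j\le\Lambda_0|t_j|^{-1/8}$ and $|t_j|\le2^{-j}$, the number
\[
R_0=2+\sum_j2\Lambda_j^2|t_j|^{1/2}
\]
is finite. Take $\varepsilon_0=a_0$. By induction on $j$, and because $a_{j+1}\lesssim|t_j|^{-2\eta}$,
\[
|u(t,x)|\lesssim|t|^{-2\eta}\qquad\text{on }[-1,0)\times B(x_0,2).
\]
Interpolating this with a high derivative bound in \eqref{typeI}, on balls of radius $|t|^{1/2}$, we obtain $|\nabla u|\lesssim|t|^{-1/2-3\eta}$ on $B(x_0,1)$.

\emph{Step 3.} Let $v=\zeta u$, where $\zeta\in C_c^\infty(B(x_0,1))$ equals $1$ near $x_0$. By Step 2 and the choice of $\eta$,
\[
\|iv_t+\Delta v\|_\infty\lesssim|t|^{-3/4}.
\]
Put $\kappa=1/(8d)$ and $t_\lambda=-\lambda^{\kappa-2}$. For $t\le t_\lambda$, \eqref{typeI} with $|\beta|$ large gives $\|\Pi_\lambda v(t)\|_\infty\lesssim\lambda^{-1}$. For $t>t_\lambda$, Duhamel's formula from time $t_\lambda$ and \eqref{mult} give
\[
\|\Pi_\lambda v(t)\|_\infty\lesssim\lambda^{1/8}\big(\lambda^{-1}+|t_\lambda|^{1/4}\big)\lesssim\lambda^{-1/4}.
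\]
Summing over $\lambda$, we find that $v$ is bounded on $[-1,0)\times\R^d$. So $x_0\notin\cB(u)$. This proves Lemma \ref{epsreg}, and with it Theorem \ref{upper}.

\appendix
\section{Proof of Lemma \ref{exist}}
In both cases $0<s_k<1$. Multiply \eqref{ode} by $r^{k-1}\bar P$, take the imaginary part and integrate. This gives
\begin{equation}\label{flux}
r^{k-1}\Im(\bar PP')+\frac{r^k}4|P|^2=\frac{s_k}2\int_0^r|P(r')|^2(r')^{k-1}dr' .
\end{equation}
If $P(r)=0$ for some $r>0$, then $P=0$ on $[0,r]$ by \eqref{flux}. If $P(0)=0$, then $P\equiv0$ by uniqueness for \eqref{ode}. So $P$ has no zeros, and it is smooth by elliptic regularity.

Put $q=rP'-\mu P$ and $\nu=k-2+\mu$. Equation \eqref{ode} gives
\begin{equation}\label{qeq}
q'+\Big(\frac{ir}2+\frac\nu r\Big)q=-\frac{\nu\mu}rP-rF(P).
\end{equation}
Let $\xi=r^2/4$. If $r^\nu q\to0$ at infinity, we can integrate \eqref{qeq} to get
\begin{equation}\label{qint}
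r^\nu q=\int_0^\infty e^{i\theta}G(\xi+\theta)\,d\theta,\qquad G(\xi)=2r^\nu\big(\nu\mu r^{-2}P+F(P)\big).
\end{equation}
All estimates below are for $r\ge1$.

\emph{Step 1: the cubic profile satisfies \eqref{tail}.} Let $k=p=3$, so that $\Re\nu=0$. Since $P$ is radial and lies in $L^4\cap\dot H^1$, we have $|P|\lesssim r^{-1/2}$. By \eqref{qeq}, the function $Z=q-2iF(P)$ satisfies
\[
Z'+\Big(\frac{ir}2+\frac\nu r\Big)Z=O\big(r^{-1}|P|+|P|^2|P'|\big)=O\big(r^{-3/2}+r^{-2}|Z|\big).
\]
So $|Z|$ converges at infinity, at the rate $O(r^{-1/2})$. The limit is zero because $\int|rP'|^2dr<\infty$. Hence $|q|+r|P'|\lesssim r^{-1/2}$.

It follows that \eqref{qint} holds as an improper integral, with $G=O(\xi^{-3/4})$ and $G'=O(\xi^{-7/4})$. An integration by parts gives $|q|\lesssim r^{-3/2}$. Then $(r^{-\mu}P)'=r^{-\mu-1}q$ is integrable, and \eqref{tail} follows.

\emph{Step 2: a lower bound.} We may now use \eqref{tail} in both cases. It gives $r^\nu q=O(r^{2s_k-2})\to0$, as well as $G=O(\xi^{s_k-2})$ and $G'=O(\xi^{s_k-3})$. Integrating by parts in \eqref{qint}, we get $|q|\lesssim r^{-\alpha-2}$. Thus $r^{-\mu}P=c+O(r^{-2})$ for some $c\in\C$. If $c$ were zero, the left side of \eqref{flux} would tend to zero, which is impossible. So $|P|\sim r^{-\alpha}$.

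\emph{Step 3: higher derivatives.} Suppose that $|P^{(l)}|\lesssim r^{-\alpha-l}$ for $l\le j$, which is true for $j=1$. By Step 2 and the chain rule, $|G^{(l)}|\lesssim\xi^{s_k-2-l}$ for $l\le j$. Differentiating \eqref{qint} in $\xi$ gives $|\partial_\xi^l(r^\nu q)|\lesssim\xi^{s_k-1-l}$, and so $|q^{(l)}|\lesssim r^{-\alpha-l}$ for $l\le j$. Since $P'=(q+\mu P)/r$, the bound on $P^{(j+1)}$ follows.

We have shown that $U=\tau^{\mu/2}P(|y|/\sqrt\tau)$ satisfies $|U|\sim\rho^{-\alpha}$ and $|\partial_y^\beta U|\lesssim\rho^{-\alpha-|\beta|}$ for $\tau>0$ and all $\beta$. By the equation, every derivative of $U$ in $(\tau,y)$ is then bounded on each set where $\rho\sim1$. So $U$ extends smoothly to $\HH$, and the extension has no zeros. This proves Lemma \ref{exist}.

\end{document}
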